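\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}
\usepackage[capitalize]{cleveref}

\def\bE{\mathbb{E}}
\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\la{\langle}
\def\ra{\rangle}
\def\sd{\mathbin{\triangle}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title{The mean-field bound for Ising spin glasses on arbitrary graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an Ising spin glass with centered Gaussian couplings has no spin glass order at or above its mean-field temperature, on every graph. In particular, the Edwards-Anderson model on $\bZ^d$ has zero order parameter for $2d\beta^2\le 1$ and finite spin glass susceptibility for $2d\beta^2<1$. For any symmetric coupling law with unit variance and an exponential moment, including $\pm1$ couplings, we show that the highest reconstruction temperature among graphs of maximum degree $\Delta$ satisfies $T^2=\Delta+O(1)$. Trees are therefore asymptotically extremal.

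The proof tracks the $\chi^2$-capacity of a binary memoryless symmetric channel, as does Gu's analysis of broadcasting on hypertrees. Cycles add a second-order term of uncontrolled sign to the recursion. We cancel it against the second-order loss in combining messages, and use the Brascamp-Lieb inequality to carry out the cancellation to all orders.
\end{abstract}

\section{Introduction}\label{sec:intro}

\subsection{Spin glasses on graphs}
An Ising spin glass is specified by a finite graph $G=(V,E)$ and independent couplings $(K_e)_{e\in E}$, each with a law symmetric about zero. The main example is $K_e=\beta J_e$, where $\beta$ is the inverse temperature and the $J_e$ are i.i.d.\ with variance one. We also fix a boundary $B\subseteq V$ and a non-random weight $\nu:\{\pm\}^B\to\bR_{\ge0}$ that is not identically zero. The Gibbs measure on $\{\pm\}^V$ is
\begin{align}\label{eqn:gibbs}
\mu(\sigma)=\frac1Z\,\nu(\sigma_B)\exp\Big(\sum_{\{x,y\}\in E}K_{xy}\sigma_x\sigma_y\Big).
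\end{align}
A constant $\nu$ gives the free boundary condition, and a point mass gives a fixed one. We write $\la\cdot\ra$ for expectation under $\mu$, $\la\cdot\ra_\tau$ for expectation given $\sigma_B=\tau$, and $\bE$ for expectation over the couplings.

For $A\subseteq V$, put $\sigma_A=\prod_{x\in A}\sigma_x$ when it appears inside a bracket, and define
\begin{align}\label{eqn:u}
u_A=\bE\sum_\tau \mu(\sigma_B=\tau)\,\la\sigma_A\ra_\tau^2 .
\end{align}
We abbreviate $u_{\{v\}}$ to $u_v$. This quantity covers the usual notions of spin glass order.
\begin{itemize}
\item For a fixed boundary condition, $u_v=\bE\la\sigma_v\ra^2$ is the finite-volume Edwards-Anderson order parameter.
\item For $B=\emptyset$, $u_{\{x,y\}}=\bE\la\sigma_x\sigma_y\ra^2$ is the spin glass correlation function.
\item In general, $u_v$ measures how well $\sigma_v$ can be reconstructed from the couplings and the boundary spins of a Gibbs sample.
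\end{itemize}

For a ferromagnet of degree $\Delta$, it is classical that mean-field theory bounds the critical temperature: there is no order when $\Delta\beta<1$ \cite{Gri67,Fis67,Sim80}. For a spin glass, mean-field theory \cite{EA75} puts the transition at $\Delta\beta^2=1$. The corresponding question is whether this value is also a bound on every graph. To our knowledge it has remained open, even on $\bZ^d$ with $d$ large.

The threshold is known when the graph has a mean-field structure. For the Sherrington-Kirkpatrick model, see \cite{ALR87}. On the $\Delta$-regular tree it is the Kesten-Stigum (KS) threshold $(\Delta-1)\bE\tanh^2(\beta J)=1$ \cite{KS66,CCST86,BRZ95,EKPS00}, and for sparse random graphs see \cite{GT04,GM07}. On lattices, comparison with a ferromagnet or with percolation \cite{New97} reaches only $\beta$ of order $1/\Delta$. The high-temperature analysis of \cite{FZ87} exploits the random signs, but needs $\beta$ to be sufficiently small. The KS bound does hold on all graphs for the planted model, that is, on the Nishimori line \cite{AB20,PW20}; see \cite{OO24} for the mean-field question there. That proof uses the Bayesian structure of the planted model, which \eqref{eqn:gibbs} lacks.

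Our main result answers the question for Gaussian couplings. Let
\begin{align}
\Gamma(s)=\bE_{g\sim N(0,s)}\cosh^3 g=\tfrac14\big(e^{9s/2}+3e^{s/2}\big),\qquad\text{so that}\quad\Gamma(1)<24 .
\end{align}

\begin{theorem}[Mean-field bound]\label{thm:gauss}
Let $K_e\sim N(0,s_e)$ be independent, and let $\rho=\max_v\sum_w s_{vw}$. For every $G$, $B$, $\nu$, and every $A\subseteq V$ of odd size with $\dist(A,B)\ge L\ge1$, the following hold.
\begin{enumerate}[label=(\roman*)]
\item If $\rho<1$, then $u_A\le\rho^L$.
\item If $\rho\le1$, then $u_A\le 24/(24+L)$.
\item If $\rho>1$, then $u_A\le\Gamma(\rho)(1-\rho^{-1})/(1-\rho^{-L})$.
\end{enumerate}
\end{theorem}

The constant $1$ is optimal, and it is the same for other coupling laws. Fix the law of $J$. We say that \emph{reconstruction is impossible at degree $\Delta$} if $u_v\to0$ as $\dist(v,B)\to\infty$, uniformly over all $B$, $\nu$, and graphs of maximum degree at most $\Delta$. Let $\beta_*(\Delta)$ be the supremum of those $\beta_0$ for which this holds at every $\beta\le\beta_0$, and let $T_*(\Delta)=1/\beta_*(\Delta)$.

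\begin{theorem}[Reconstruction threshold over all graphs]\label{thm:degree}
Suppose that $J$ is symmetric, $\bE J^2=1$, and $\bE e^{c|J|}<\infty$ for some $c>0$. Then $T_*(\Delta)^2=\Delta+O(1)$, where the implied constant depends only on the law of $J$. More precisely,
\begin{enumerate}[label=(\roman*)]
\item if $J$ is Gaussian and $\Delta\ge11$, then $\Delta-4\le T_*(\Delta)^2\le\Delta$;
\item if $J$ is uniform on $\{\pm1\}$ and $\Delta\ge5$, then $\Delta-2\le T_*(\Delta)^2\le\Delta+100$.
\end{enumerate}
\end{theorem}
The lower bounds come from trees and are classical. The upper bounds are the new part. We do not determine the $O(1)$ term.

\subsection{Applications}
\paragraph{The Edwards-Anderson model}
Let $\Lambda_L=[-L,L]^d\cap\bZ^d$, with nearest-neighbor edges and with $B$ the set of sites having a coordinate equal to $\pm L$. Define
\[
q_L=\max_{\tau}\bE\la\sigma_0\ra_\tau^2 .
\]
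For a finite subgraph of $\bZ^d$ or a $d$-dimensional torus, with $B=\emptyset$, define the spin glass susceptibility by $\chi_{\rm SG}=\max_y\sum_x\bE\la\sigma_x\sigma_y\ra^2$.

\begin{theorem}[Absence of spin glass order on $\bZ^d$]\label{thm:ea}
Let $d\ge1$.
\begin{enumerate}[label=(\roman*)]
\item Let $J$ be standard Gaussian and $r=2d\beta^2$. If $r\le1$, then $q_L\le24/(24+L)$. If $r<1$, then $q_L\le r^L$ and $\chi_{\rm SG}\le1/(1-r)$.
\item Let $J$ be uniform on $\{\pm1\}$ and $\beta^2\le1/(2d+100)$. Then $r=2d\beta^2(1+96\beta^2)$ is less than $1$, $q_L\le r^L$, and $\chi_{\rm SG}\le1/(1-r)$.
\end{enumerate}
\end{theorem}
Large-dimension expansions predict that $2d\beta_c^2\to1$ as $d\to\infty$ \cite{FS90}. \Cref{thm:ea} proves the lower bound in this prediction. The upper bound would require proving that a spin glass phase exists, which we do not address.

\paragraph{General variance profiles}
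The method needs no bound on the degree. Let $S=(s_{xy})$ be the matrix of variances, and let $R=|V|^{-1}\sum_x\sigma_x\sigma'_x$ be the overlap of two independent samples from $\mu$.

\begin{theorem}[Green's function bound]\label{thm:green}
Let $K_{xy}\sim N(0,s_{xy})$ be independent and $B=\emptyset$. If the operator norm of $S$ satisfies $\|S\|<1$, then
\[
\bE\la\sigma_x\sigma_y\ra^2\le\big((I-S)^{-1}\big)_{xy}\quad\text{for all }x,y,
\qquad
\bE\la R^2\ra\le\frac1{|V|\,(1-\|S\|)} .
\]
\end{theorem}
This applies at every finite size to long-range, Kac, and multi-species models. For the Sherrington-Kirkpatrick model on $N$ spins it gives $\bE\la R^2\ra\le1/(N(1-\beta^2))$ throughout $\beta<1$.

\subsection{Our method}
We first recall two existing approaches and where they stop.

\paragraph{Previous methods}
On a tree, $u_v$ is the $\chi^2$-capacity of a binary memoryless symmetric (BMS) channel. It contracts along edges and is subadditive under the $\star$-product, which combines conditionally independent observations. This gives the KS bound. In the planted model on a general graph, each coupling is a noisy observation of a product of two spins, and the less-noisy preorder allows it to be replaced by an erasure channel with the same $\chi^2$-capacity \cite{AB20,PW20}. In \eqref{eqn:gibbs} the couplings are not conditionally independent given the spins, so this replacement is unavailable.

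A second approach uses gauge symmetry. Under a fixed boundary condition, $\la\sigma_v\ra$ is an odd function of the couplings at $v$, so the Gaussian Poincar\'e inequality bounds its second moment. The derivative in $K_{vw}$ is $\la\sigma_w\ra-\la\sigma_v\ra\la\sigma_v\sigma_w\ra$. The last factor need not be small in rare unfrustrated regions. Bounding it by $1$ gives decay only for $\rho<1/4$.

\paragraph{Our method}
Our argument has a parallel in the work of Gu \cite{Gu26}, who studied broadcasting on hypertrees. There, one step of the $\chi^2$-capacity recursion has an unfavorable second-order term. Gu observed that the $\star$-power has a favorable second-order term, which subadditivity throws away and which can pay for the first. The step is then bounded by a scalar function $f$ with $f(x)<x$, even at the KS threshold. We follow Gu in using such a function at the threshold, and show that a similar cancellation pays for cycles.

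\paragraph{The second-order cancellation}
The following computation is only motivation. Fix a boundary condition, and give each coupling at $v$ variance $s$. In the system with $v$ deleted, let $b_w=\la\sigma_w\ra$ and $C_{ww'}=\la\sigma_w\sigma_{w'}\ra$ for the neighbors of $v$. Averaging over the couplings at $v$ gives, as $s\to0$,
\[
\bE\la\sigma_v\ra^2=s|b|^2-2s^2|b|^2-2s^2\sum_{w\ne w'}b_wC_{ww'}b_{w'}+O(s^3).
\]
On a tree $C_{ww'}=b_wb_{w'}$, and the sum helps us. With cycles it can have either sign. The term $-2s^2|b|^2$ is a $\star$-power loss: a Gaussian edge is a limit of many weak parallel edges, and its $\chi^2$-capacity is $s-2s^2+O(s^3)$. Together the two second-order terms equal $-2s^2b^\top Cb$. This is never positive, because $C$ is positive semidefinite.

To make this exact, we differentiate only the numerator of the Gibbs expectation and move the partition functions into the law of the couplings. The matrix $C$ then appears in the Hessian of the new potential, with the favorable sign, and the Brascamp-Lieb inequality applies. The result is an analogue of the ferromagnetic inequalities of \cite{Gri67,Sim80}, with a concave correction that handles $\rho=1$. Gaussian measures tilted by negative powers of a partition function have been studied for a different purpose in \cite{Che23}.

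\paragraph{Comparison of coupling laws}
In \cite{Gu26}, a general BMS channel is compared with a canonical channel of the same $\chi^2$-capacity. Our canonical edge is Gaussian. We show that the effect of an edge on $u_A$ is determined by its $\chi^2$-capacity, up to a fourth-order error that is itself proportional to quantities of the form \eqref{eqn:u}. Lindeberg's replacement argument then closes the recursion for other coupling laws.

\subsection{Organization}
\Cref{sec:prelim} collects the background. \Cref{sec:step} proves the one-step bound for Gaussian couplings, and \cref{sec:compare} extends it to other laws. \Cref{sec:threshold} proves \cref{thm:gauss,thm:degree}, and \cref{sec:app} proves \cref{thm:ea,thm:green}. \Cref{sec:discuss} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Gauge symmetry and BMS channels}
Sums over $\tau$ always range over configurations with $\nu(\tau)>0$. If $B=\emptyset$, there is one such configuration. We write $\mu(\tau)=\mu(\sigma_B=\tau)$, and set $s_{vw}=0$ when $\{v,w\}\notin E$. Note that $0\le u_A\le1$, $u_\emptyset=1$, and
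\[
\sigma_A\sigma_v\sigma_w=\sigma_{A\sd\{v,w\}}\qquad(v\ne w).
\]

Let $v\notin B$. Negating $\sigma_v$ together with all couplings at $v$ leaves the weight in \eqref{eqn:gibbs} unchanged. We call this the \emph{gauge flip} at $v$. It preserves the joint law of $(K,\sigma)$. Hence $\sigma_v$ is uniform, and $\sigma_v\mapsto(K,\sigma_B)$ is a BMS channel. The $\chi^2$-capacity of a BMS channel is the second moment of the posterior mean of its input, which here is $u_v$.

An isolated edge with coupling $K_e$ is also a BMS channel, with $\chi^2$-capacity $\bE\tanh^2K_e$. We will use the elementary bounds
\begin{align}\label{eqn:tanh}
k^2-\tfrac23k^4\le\tanh^2k\le k^2\qquad(k\in\bR).
\end{align}

\subsection{The Brascamp-Lieb inequality}
\begin{lemma}[{\cite[Theorem 4.1]{BL76}}]\label{lem:bl}
Let $W\in C^2(\bR^N)$ have positive definite Hessian everywhere, and suppose that $e^{-W}$ is integrable. Let $\pi$ be the probability measure with density proportional to $e^{-W}$. Then every $F\in C^1(\bR^N)\cap L^2(\pi)$ satisfies
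\[
\Var_\pi F\le\int\nabla F^\top(\nabla^2W)^{-1}\nabla F\,d\pi .
\]
\end{lemma}
If $W$ is even and $F$ is odd, then $F$ has mean zero, and the normalizing constant cancels:
\begin{align}\label{eqn:bl}
\int F^2e^{-W}\le\int\nabla F^\top(\nabla^2W)^{-1}\nabla F\;e^{-W}.
\end{align}

\section{The one-step bound}\label{sec:step}
In this section only the couplings at one vertex need to be Gaussian.

\begin{proposition}\label{prop:step}
Let $v\in A\setminus B$. Suppose that the couplings at $v$ satisfy $K_{vw}\sim N(0,s_{vw})$ with $s_{vw}\ge0$, and are independent of each other and of the remaining couplings. Put
\[
s=\sum_ws_{vw},\qquad x=\sum_ws_{vw}\,u_{A\sd\{v,w\}} .
\]
Then
\begin{align}\label{eqn:step}
u_A\le\frac{x}{1+x/\Gamma(s)}\le x .
\end{align}
\end{proposition}

\begin{proof}
Discard the edges at $v$ with zero variance. If none remain, then $\la\sigma_A\ra_\tau=0$ by the gauge flip, and we are done. Otherwise condition on all couplings away from $v$. Let $k=(K_{vw})_w\in\bR^N$, let $D$ be the diagonal matrix with entries $s_{vw}$, and let $h=\sum_wk_w\sigma_w$ be the local field at $v$.

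\emph{Step 1: change of measure.} Fix $\tau$. Let $\omega_k(\sigma)$ be the unnormalized weight in \eqref{eqn:gibbs}, and set
\[
Z_\tau(k)=\sum_{\sigma:\,\sigma_B=\tau}\omega_k(\sigma),\qquad
Z(k)=\sum_\sigma\omega_k(\sigma),\qquad
F(k)=Z_\tau(k)\,\la\sigma_A\ra_\tau .
\]
Since $v\in A\setminus B$, the gauge flip shows that $Z_\tau$ and $Z$ are even in $k$ and that $F$ is odd. Differentiating the sum that defines $F$ gives
\begin{align}\label{eqn:grad}
\nabla F=Z_\tau\,m,\qquad m_w=\la\sigma_{A\sd\{v,w\}}\ra_\tau .
\end{align}
Define the even function
\[
W(k)=\tfrac12k^\top D^{-1}k+\log Z_\tau(k)+\log Z(k).
\]
The functions $\log Z_\tau$ and $\log Z$ are convex and even, so they are minimized at $k=0$. Hence $e^{-W}$ is integrable. Moreover,
\begin{align}\label{eqn:weight}
Z_\tau^2\,e^{-W}=\mu(\tau)\,e^{-k^\top D^{-1}k/2}.
\end{align}
As $|F|\le Z_\tau$, the function $F^2e^{-W}$ is integrable too.

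\emph{Step 2: the Hessian.} Let $y\in\bR^N$ and $Y=\sum_wy_w\sigma_w$. Then $y^\top(\nabla^2\log Z_\tau)y$ is the variance of $\sigma_vY$ under $\la\cdot\ra_\tau$. Given all the other spins, $\sigma_v$ has mean $\tanh h$ and variance $\cosh^{-2}h$. The law of total variance gives
\[
y^\top(\nabla^2\log Z_\tau)y\ge\la Y^2\cosh^{-2}h\ra_\tau .
\]
Put $\gamma=\la\cosh^2h\ra_\tau$. By Cauchy-Schwarz,
\[
(y^\top m)^2=\la\sigma_{A\setminus\{v\}}Y\ra_\tau^2\le\gamma\,\la Y^2\cosh^{-2}h\ra_\tau .
\]
Since $\log Z$ is convex, it follows that $\nabla^2W\succeq D^{-1}+mm^\top/\gamma$. With $X=m^\top Dm$, the rank-one inversion formula yields
\begin{align}\label{eqn:inverse}
m^\top(\nabla^2W)^{-1}m\le m^\top\big(D^{-1}+mm^\top/\gamma\big)^{-1}m=\frac{X\gamma}{X+\gamma}.
\end{align}

\emph{Step 3: averaging.} Substitute \eqref{eqn:grad}, \eqref{eqn:weight}, and \eqref{eqn:inverse} into \eqref{eqn:bl}. Writing $\bE_k$ for the Gaussian expectation over $k$, we get
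\[
\bE_k\big[\mu(\tau)\la\sigma_A\ra_\tau^2\big]\le\bE_k\Big[\mu(\tau)\frac{X\gamma}{X+\gamma}\Big].
\]
Sum over $\tau$ and average over the remaining couplings. On $X\ge0$, $\gamma>0$, the function $X\gamma/(X+\gamma)$ is jointly concave and is non-decreasing in each variable. We have
\[
\bE\sum_\tau\mu(\tau)X=x,\qquad
\bar\gamma:=\bE\sum_\tau\mu(\tau)\gamma=\bE\la\cosh^2h\ra .
\]
Jensen's inequality therefore gives $u_A\le x\bar\gamma/(x+\bar\gamma)$, once we know that $\bar\gamma$ is finite.

It remains to show that $\bar\gamma\le\Gamma(s)$. Let $\la\cdot\ra'$ denote the Gibbs expectation with $v$ deleted, which does not depend on $k$. Summing out $\sigma_v$ gives
\[
\la\cosh^2h\ra=\frac{\la\cosh^3h\ra'}{\la\cosh h\ra'}\le\la\cosh^3h\ra' .
\]
For each fixed spin configuration, $h\sim N(0,s)$. So the right side has expectation $\Gamma(s)$.
\end{proof}

\section{Comparison of coupling laws}\label{sec:compare}
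We first bound the effect of changing the law of one edge, and then change all edges at a vertex. For symmetric random variables $K$ and $K'$, define
\begin{align}\label{eqn:eps}
\epsilon(K,K')=5\,\big|\bE\tanh^2K-\bE\tanh^2K'\big|+9\,\bE\sinh^4K+9\,\bE\sinh^4K' .
\end{align}

\begin{lemma}[Replacing one edge]\label{lem:replace}
Consider three systems that differ only in the law of the coupling on an edge $e$, which is that of $K$, $K'$, and $0$, respectively. Denote their quantities \eqref{eqn:u} by $u$, $u'$, and $u^0$. If $\epsilon(K,K')<\infty$, then for every $A\subseteq V$,
\[
|u_A-u'_A|\le\epsilon(K,K')\,\big(u^0_A+u^0_{A\sd e}\big).
\]
\end{lemma}

\begin{proof}
Fix the other couplings and fix $\tau$. In the system with $K_e=0$, let $\mu^0(\tau)$ be the probability of $\tau$, and put
\[
p=\la\sigma_A\ra^0_\tau,\qquad q=\la\sigma_{A\sd e}\ra^0_\tau,\qquad a=\la\sigma_e\ra^0_\tau,\qquad b=\la\sigma_e\ra^0 .
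\]
Setting $K_e=k$ multiplies each weight by a constant times $1+t\sigma_e$, where $t=\tanh k$. Thus
\[
\mu(\tau)=\mu^0(\tau)\frac{1+ta}{1+tb},\qquad
\la\sigma_A\ra_\tau=\frac{p+tq}{1+ta},\qquad
\mu(\tau)\la\sigma_A\ra_\tau^2=\mu^0(\tau)\frac{(p+tq)^2}{(1+ta)(1+tb)} .
\]
Expand the last fraction as $\sum_{n\ge0}r_nt^n$. Since $|a|,|b|\le1$, the coefficient of $t^n$ in $1/((1+ta)(1+tb))$ has absolute value at most $n+1$. So $r_0=p^2$, and for $n\ge1$,
\[
|r_n|\le(n+1)p^2+2n|pq|+(n-1)q^2\le(2n+1)(p^2+q^2).
\]
The even terms of order at least four are controlled by
\[
\sum_{n\ge4,\ n\text{ even}}(2n+1)t^n=\frac{t^4(9-5t^2)}{(1-t^2)^2}\le9\sinh^4k .
\]
This also shows that the full series is absolutely integrable under either law, so we may integrate term by term. The odd terms vanish by symmetry. The term $r_0$ is the same for both laws, and $|r_2|\le5(p^2+q^2)$. Hence the two averages of $\mu(\tau)\la\sigma_A\ra_\tau^2$ differ by at most
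\[
\epsilon(K,K')\,\mu^0(\tau)\,(p^2+q^2).
\]
Summing over $\tau$ and averaging over the other couplings proves the claim.
\end{proof}

\begin{proposition}\label{prop:general}
Let the couplings be independent and symmetric, with $\bE\sinh^4K_e<\infty$. Let $s_e=\bE K_e^2$ and $\epsilon_e=\epsilon(K_e,g_e)$, where $g_e\sim N(0,s_e)$. Put
\[
r=\max_v\sum_w(s_{vw}+2\epsilon_{vw}).
\]
\begin{enumerate}[label=(\roman*)]
\item If $|A|$ is odd and $\dist(A,B)\ge L$, then $u_A\le r^L$.
\item If $B=\emptyset$ and $r<1$, then $\sum_x\bE\la\sigma_x\sigma_y\ra^2\le1/(1-r)$ for every $y$.
\end{enumerate}
\end{proposition}

\begin{proof}
Call a system a \emph{hybrid} if its couplings are independent and each edge $e$ carries the law of $K_e$, of $g_e$, or of $0$. Let $u_A^*$ be the maximum of $u_A$ over the finitely many hybrids. Distances always refer to the original graph.

Take a hybrid and a vertex $v\in A\setminus B$. One edge at a time, replace each law $K_{vw}$ at $v$ by $g_{vw}$. Every system met along the way is a hybrid, and so is each of them with one coupling set to zero. By \cref{lem:replace}, the replacement on $\{v,w\}$ changes $u_A$ by at most $\epsilon_{vw}(u^*_A+u^*_{A\sd\{v,w\}})$. \Cref{prop:step} applies to the final system. Therefore
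\begin{align}\label{eqn:hybrid}
u_A^*\le\sum_w\Big[(s_{vw}+\epsilon_{vw})\,u^*_{A\sd\{v,w\}}+\epsilon_{vw}\,u_A^*\Big].
\end{align}

For (i), let $U_L$ be the maximum of $u_A^*$ over sets of odd size with $\dist(A,B)\ge L$, taken to be $0$ if there are none. Let $A$ be such a set with $L\ge1$, and pick $v\in A$. For every neighbor $w$ of $v$, the set $A\sd\{v,w\}$ has odd size and is at distance at least $L-1$ from $B$. So \eqref{eqn:hybrid} gives $U_L\le rU_{L-1}$, and $U_0\le1$.

For (ii), let $\phi(x)=u^*_{\{x\}\sd\{y\}}$, so that $\phi(y)=1$. Apply \eqref{eqn:hybrid} with $v=x$ for each $x\ne y$. This gives $\phi\le\mathbf 1_y+M\phi$ entrywise, where
\[
M_{xw}=s_{xw}+\epsilon_{xw}\quad(w\ne x),\qquad M_{xx}=\sum_w\epsilon_{xw}.
\]
The matrix $M$ is symmetric and non-negative, with row sums at most $r$. Summing over $x$ gives $\sum_x\phi(x)\le1+r\sum_x\phi(x)$.
\end{proof}

\section{Reconstruction thresholds}\label{sec:threshold}

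\subsection{Gaussian couplings}
\begin{proof}[Proof of \cref{thm:gauss}]
We may assume $\rho>0$. Let $U_L$ be the maximum of $u_A$ over sets of odd size with $\dist(A,B)\ge L$, again $0$ if there are none. As in the proof of \cref{prop:general}, one step keeps the size of $A$ odd and lowers its distance to $B$ by at most one. The middle expression in \eqref{eqn:step} is increasing in $x$ and in $s$. Hence
\[
U_L\le f(U_{L-1}),\qquad f(z)=\frac{\rho z}{1+\rho z/\Gamma(\rho)} .
\]
Since $f$ is increasing, $U_0\le1$, and $1/f(z)=1/(\rho z)+1/\Gamma(\rho)$, induction gives
\[
U_L\le\Big(\rho^{-L}+\frac1{\Gamma(\rho)}\sum_{i=0}^{L-1}\rho^{-i}\Big)^{-1}.
\]
Dropping the sum gives (i). If $\rho\le1$, then every $\rho^{-i}$ is at least $1$ and $\Gamma(\rho)<24$, which gives (ii). Dropping $\rho^{-L}$ gives (iii).
\end{proof}

\subsection{Other coupling laws}\label{sec:other}
We now prove the upper bounds on $T_*(\Delta)$. For Gaussian couplings, $T_*(\Delta)^2\le\Delta$ follows from \cref{thm:gauss}(ii).

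\paragraph{Case $J=\pm1$}
Suppose that $\beta^2\le1/(\Delta+100)$, and let $g\sim N(0,\beta^2)$. By \eqref{eqn:tanh}, both $\tanh^2\beta$ and $\bE\tanh^2g$ lie in $[\beta^2-2\beta^4,\beta^2]$. Since $\beta^2\le1/100$,
\begin{align*}
\sinh^4\beta&\le\beta^4\cosh^4\beta\le\beta^4e^{2\beta^2}\le1.03\,\beta^4,\\
\bE\sinh^4g&=\tfrac18\big(e^{8\beta^2}-4e^{2\beta^2}+3\big)\le3\beta^4+\tfrac{32}3\beta^6e^{8\beta^2}\le3.12\,\beta^4 .
\end{align*}
Thus $\epsilon_e\le(10+9\cdot4.15)\beta^4\le48\beta^4$. The parameter $r$ of \cref{prop:general} then satisfies
\begin{align}\label{eqn:pm}
r\le\Delta\beta^2(1+96\beta^2)\le\frac{\Delta(\Delta+196)}{(\Delta+100)^2}<1 .
\end{align}
So $u_v$ decays exponentially in $\dist(v,B)$, and $T_*(\Delta)^2\le\Delta+100$.

\paragraph{General $J$}
Use \eqref{eqn:tanh} and the bound $\sinh^4(\beta J)\le\beta^4J^4e^{4\beta|J|}$. They give a constant $C$, depending only on the law of $J$, such that $2\epsilon_e\le C\beta^4$ whenever $\beta\le c/8$. Enlarge $C$ so that $C\ge64/c^2$. If $\beta^2\le1/(\Delta+C)$, then $\beta\le c/8$ and
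\[
r\le\Delta\beta^2(1+C\beta^2)\le\frac{\Delta(\Delta+2C)}{(\Delta+C)^2}<1 .
\]
Hence $T_*(\Delta)^2\le\Delta+C$.

\subsection{Trees}
The lower bounds on $T_*(\Delta)$ use the second moment argument of \cite{KS66,EKPS00}, which we include for completeness. Let $G$ be the rooted tree of depth $L$ in which every non-leaf has $b=\Delta-1$ children. Let $o$ be the root, let $B$ be the set of leaves, and let $\nu\equiv1$. Put $\eta=\bE\tanh^2(\beta J)$, and suppose that $b\eta>1$.

Given the couplings, the edge products $\sigma_e$ are independent with means $\tanh K_e$. For a leaf $x$, let $t_x$ be the product of $\tanh K_e$ along the path from $o$ to $x$. Define $H=\sum_{x\in B}t_x\sigma_x$, which is a function of $(K,\sigma_B)$. Then $\bE\la\sigma_oH\ra=(b\eta)^L$.

If the last common ancestor of two leaves $x,y$ has depth $j$, then $\bE[t_xt_y\la\sigma_x\sigma_y\ra]=\eta^{2L-j}$. There are at most $b^{2L-j}$ such ordered pairs. So $\bE\la H^2\ra\le(b\eta)^{2L}/(1-(b\eta)^{-1})$, and Cauchy-Schwarz gives
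\[
u_o\ge\frac{(\bE\la\sigma_oH\ra)^2}{\bE\la H^2\ra}\ge1-\frac1{b\eta}\qquad\text{for every }L .
\]

By \eqref{eqn:tanh}, $\eta\ge\beta^2-\kappa\beta^4$ with $\kappa=\frac23\bE J^4$. At $\beta^2=1/(\Delta-C')$, where $C'<\Delta$, the condition $b\eta>1$ therefore holds as soon as
\[
(\Delta-1)(\Delta-C'-\kappa)>(\Delta-C')^2 .
\]
For $C'=\kappa+2$, this is true for all large $\Delta$. For Gaussian $J$, it holds with $\kappa=2$ and $C'=4$ when $\Delta\ge11$. For $J=\pm1$, it holds with $\kappa=\frac23$ and $C'=2$ when $\Delta\ge5$. In each case $T_*(\Delta)^2\ge\Delta-C'$.

\paragraph{Summary}
These lower bounds and the upper bounds of \cref{sec:other} prove \cref{thm:degree}.

\section{Applications}\label{sec:app}

\subsection{General variance profiles}
\begin{proof}[Proof of \cref{thm:green}]
Fix $y$, and let $\phi(x)=\bE\la\sigma_x\sigma_y\ra^2=u_{\{x\}\sd\{y\}}$. We have $\phi(y)=1$. For $x\ne y$, \cref{prop:step} with $v=x$ gives $\phi(x)\le\sum_ws_{xw}\phi(w)$. Thus
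\begin{align}\label{eqn:simon}
\phi\le\mathbf 1_y+S\phi\quad\text{entrywise}.
\end{align}
The entries of $S$ are non-negative and $S^n\to0$. Iterating \eqref{eqn:simon} gives $\phi\le\sum_{n\ge0}S^n\mathbf 1_y=(I-S)^{-1}\mathbf 1_y$. With $\mathbf 1$ the all-ones vector,
\[
\bE\la R^2\ra=\frac1{|V|^2}\sum_{x,y}\bE\la\sigma_x\sigma_y\ra^2
\le\frac{\mathbf 1^\top(I-S)^{-1}\mathbf 1}{|V|^2}\le\frac1{|V|\,(1-\|S\|)} .\qedhere
\]
\end{proof}

\subsection{The Edwards-Anderson model}
\begin{proof}[Proof of \cref{thm:ea}]
In $\Lambda_L$ the origin is at distance $L$ from $B$. If $\nu$ is the point mass at $\tau$, then $u_0=\bE\la\sigma_0\ra_\tau^2$. For Gaussian couplings, the bounds on $q_L$ follow from \cref{thm:gauss} with $\rho\le2d\beta^2$. The bound on $\chi_{\rm SG}$ follows by summing \eqref{eqn:simon} over $x$, since the column sums of $S$ are at most $2d\beta^2$. For $\pm1$ couplings, apply \cref{prop:general} and \eqref{eqn:pm} with $\Delta=2d$.
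\end{proof}

\section{Discussions}\label{sec:discuss}

\paragraph{Uniqueness}
We have shown that the spin-flip symmetry is unbroken and that spin correlations decay. We have not shown that the infinite-volume Gibbs measure is unique. The weight $\nu$ may not depend on the couplings, although the boundary spins sampled from $\mu$ do depend on them. Some such restriction is necessary on general graphs. On a tree with $\pm1$ couplings, a boundary condition adapted to the couplings produces order once $(\Delta-1)\tanh\beta>1$. Whether uniqueness holds on $\bZ^d$ throughout $2d\beta^2<1$ is open. A first step would be to prove that the influence of the boundary on even observables also decays.

\paragraph{The Bethe value}
\Cref{thm:degree} leaves open whether the regular tree is exactly extremal, that is, whether $(\Delta-1)\bE\tanh^2(\beta J)\le1$ rules out reconstruction on every graph of maximum degree $\Delta$. Our argument spends the difference between $\beta^2$ and $\bE\tanh^2(\beta J)$ on the worst possible correlations among the neighbors of a vertex. Reaching the Bethe value seems to require information about the average sign of those correlations.

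\paragraph{External fields}
The proof uses the gauge flip to make the function $F$ odd. In an external field, the natural question concerns truncated correlations, and the mean-field prediction is the de Almeida-Thouless line. We do not know an analogue of \cref{prop:step} for truncated correlations.

\end{document}
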